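# Closed self-shrinkers of every large genus and large entropy, by stacking spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $g$ we construct at least $\exp(cg^{1/9})$ pairwise non-congruent closed embedded self-shrinkers of genus $g$ in $\mathbb R^3$, each with entropy at least $cg^{1/9}$. We also show that, for every $N\ge2$, the shrinking sphere with multiplicity $N$ is a limit of closed embedded self-shrinkers. No computer assistance is used.

## 1. Introduction

A surface $\Sigma\subset\mathbb R^3$ is a *self-shrinker* if $H=\frac12\langle x,\nu\rangle$. Equivalently, it is critical for
$$F(\Sigma)=\frac1{4\pi}\int_\Sigma e^{-|x|^2/4}.$$
The entropy $\lambda(\Sigma)$ of a closed self-shrinker equals $F(\Sigma)$ [CM, Lemma 7.10]. The sphere $\mathbb S^2(2)$ has entropy $4/e$.

### Previous results

The following closed embedded examples are known besides the sphere.

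- In genus one there are Angenent's torus [An], of entropy about $1.85$, and Palasek's non-rotational torus [Pa].
- Møller [Mø] obtained one example of each large even genus by desingularizing the union of the sphere and Angenent's torus. His argument leaves some explicit estimates to a computer check.
- Kapouleas and McGrath [KM] doubled the sphere and Angenent's torus. Their bridges lie on a fixed number of circles, and the order of symmetry is large in terms of that number. Two circles on the sphere give every large odd genus. More circles give further examples along arithmetic progressions of genera.

Thus [Mø] and [KM] together give an example of each large genus. To my knowledge, all previous closed embedded examples have entropy below $4$, and the number of examples of genus $g$ was not known to tend to infinity with $g$. Shao and Zou [SZ] stacked any number of planes, but their shrinkers are noncompact. The Platonic shrinkers of [Ke, HMW] are not known to be compact.

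### New results

**Theorem 1.** *There are constants $c>0$ and $g_0$ such that the following hold for every integer $g\ge g_0$.*

*(a) There are at least $\exp(cg^{1/9})$ pairwise non-congruent closed, connected, embedded self-shrinkers of genus $g$ in $\mathbb R^3$. Each has entropy at least $cg^{1/9}$ and is invariant under a dihedral group of order at least $g^{8/9}$.*

*(b) There is also a closed, connected, embedded self-shrinker of genus $g$ with entropy less than $8/e$, invariant under a dihedral group of order at least $g$.*

Theorem 1 follows from a construction that is uniform in the number of sheets. Let $\Gamma_m$ be the dihedral group of order $2m$ generated by reflections in two planes that contain the $x_3$-axis and meet at angle $\pi/m$.

**Theorem 2.** *There is an absolute constant $m_0$ with the following property. Let $N\ge2$ and $k_1,\dots,k_{N-1}\ge2$ be integers, put $k=\sum k_j$, and let $m\ge\max(m_0,k^8)$ be an integer. Let $\iota\in\{0,1\}$, with $\iota=0$ if $N\geq 3$. Then there is a smooth, closed, connected, embedded, $\Gamma_m$-invariant self-shrinker $\Sigma$ such that:*

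1. *$\Sigma$ has genus $mk+\iota-N+1$.*
2. *$\big||x|-2\big|<\exp(-m^{0.7})$ on $\Sigma$, and $0<4N/e-\lambda(\Sigma)<\exp(-m^{0.7})$.*
3. *The set $\{H=0\}$ is a disjoint union of circles. Its complement has $N$ components $\Sigma_1,\dots,\Sigma_N$. Exactly $mk_j+\iota$ of the circles join $\Sigma_j$ to $\Sigma_{j+1}$, and there are no other circles.*
4. *For fixed $N$ and $m\to\infty$, $\Sigma$ converges as a varifold to $\mathbb S^2(2)$ with multiplicity $N$.*

**Corollary 3.** *For each $N\ge2$ there is a set of genera of density one, and a closed embedded self-shrinker of each such genus, such that these surfaces converge to $\mathbb S^2(2)$ with multiplicity $N$ as the genus tends to infinity. In particular $4N/e$ is an accumulation point of the entropies of closed embedded self-shrinkers.*

These surfaces are different from Møller's. We do not address small genus.

### Method

We join $N$ graphs over the sphere by small catenoidal necks. The graphs are singular solutions of the Jacobi equation, as in the linearized doubling method of Kapouleas [Ka, KM]. Stackings with alternating necks appear in [Wi, SZ]. Necks in one layer repel and necks in adjacent layers attract, as in Traizet's work [Tr]. For doublings, Chu and Stern [CS] identified the matching conditions with the gradient of a Coulomb-type energy, and the area expansion in Lemma 9 was found in [KM].

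We do not compute the positions of the necks. Section 3 uses positivity to control the neck sizes, uniformly in $N$, and shows that near-collisions do not minimize the energy. Section 4 solves the shrinker equation up to a finite-dimensional error. Section 5 removes this error by maximizing the Gaussian area over the positions. The necks are exponentially small, so crude estimates suffice.

## 2. Setup

### Constants

Fix data as in Theorem 2 and write $\Gamma=\Gamma_m$ and $n=mk+\iota$. Then $N\le k\le m^{1/8}$ and $n\le2m^{9/8}$. Put
$$\kappa=\exp(m^{0.56}),\qquad \delta=\exp(-m^{0.70}),\qquad \varepsilon=\exp(-m^{0.72}),\qquad \Lambda=m^{0.74}.$$
The constants $C,c>0$ and those implied by $O(\cdot)$ are absolute. We always assume that $m$ exceeds an absolute constant.

**The letter $K$ denotes a quantity $\delta^{-C}$, where $C$ may change from line to line.** For fixed $C,a>0$ and large $m$,
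$$(m\kappa)^C\le\delta^{-1},\qquad K\varepsilon^a=o(1),\qquad e^{-\Lambda}\le\varepsilon^C .$$

### The area functional

Let $S$ be the unit sphere, with distance $d$ and discs $B_r(p)$. Identify $S\times\mathbb R$ conformally with $\mathbb R^3\setminus\{0\}$ by $(y,z)\mapsto2e^zy$. Then $F=\mathcal A/(\pi e)$, where
$$\mathcal A(M)=\int_M\omega(z)\,dA,\qquad \omega(z)=\exp(1+2z-e^{2z})=1-2z^2+O(z^3),$$
and $dA$ is induced by the product metric. We use the product metric from now on.

The Jacobi operator of $S\times\{0\}$ is $L=\Delta+4$. It is invertible, since $4\ne l(l+1)$ for integers $l$. Its Green function, normalized by $LG(\cdot,y)=-2\pi\delta_y$, depends only on the distance $r$. For a constant $\gamma$,
$$G(r)=-\log r+\gamma+O(r^2|\log r|)\qquad(r\to0),$$
and this expansion may be differentiated.

### Configurations

Let $A$ be the $(N-1)\times(N-1)$ matrix with $2$ on the diagonal, $-1$ next to the diagonal, and $0$ elsewhere. Its eigenvalues $4\sin^2(l\pi/2N)$ lie in $[4/N^2,4]$. The entries $\min(i,j)(N-\max(i,j))/N$ of $A^{-1}$ lie in $(0,N)$.

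A *configuration* $\theta\in(0,\pi)^k$ assigns $k_j$ distinct colatitudes to each layer $j=1,\dots,N-1$. Let $P_j$ consist of the $mk_j$ points with these colatitudes and with longitudes in $j\pi/m+(2\pi/m)\mathbb Z$. Longitude is measured from a mirror of $\Gamma$, so all these points lie on mirrors. If $\iota=1$, add the north pole to $P_1$.

Put $P_0=P_N=\emptyset$, and let $P$ be the disjoint union of the $P_j$. Write $j(p)$ for the layer of $p$, and $A_{jq}=A_{j,j(q)}$, $A_{pq}=A_{j(p),j(q)}$.

Distinct $p,q\in P$ *interact* if $A_{pq}\ne0$. Sums over $p\ne q$ include only interacting pairs. Let $\operatorname{sep}\theta$ be the least distance between interacting points. **We always assume $\operatorname{sep}\theta>\delta/2$.** Points that do not interact may coincide in $S$.

### Linearized sheets

For $\beta\in\mathbb R^P$, with maximum norm $|\beta|$, define
$$u_i[\beta]=\sum_{p\in P_i}\beta_pG(\cdot,p)-\sum_{p\in P_{i-1}}\beta_pG(\cdot,p)\qquad(1\le i\le N),$$
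$$R_p(\beta)=2\gamma\beta_p+\sum_{q\ne p}A_{pq}G(p,q)\beta_q .$$
For $p\in P_j$ and $r=d(\cdot,p)\le\delta/4$,
$$u_{j+1}[\beta]-u_j[\beta]=2\beta_p\log r-R_p(\beta)+O(K|\beta|r).\tag{2.1}$$

We also need a bounded version of these differences. Let $\sigma_p$ be the uniform probability measure on the circle $C_p=\partial B_\varepsilon(p)$, and set
$$W_j[\beta]=-\sum_qA_{jq}\beta_q\int G(\cdot,y)\,d\sigma_q(y),\qquad\text{so that}\qquad LW_j[\beta]=2\pi\sum_qA_{jq}\beta_q\sigma_q.\tag{2.2}$$
At distance $r$ from $q$, the integral equals $G(\max(r,\varepsilon))\,Y(\min(r,\varepsilon))$, where $Y=1+O(r^2)$ is the regular radial solution of $LY=0$. Thus $W_j[\beta]$ is Lipschitz, $|W_j[\beta]|\le Cn|\log\varepsilon||\beta|$, and
$$W_{j(p)}[\beta]=2\beta_p\log\varepsilon-R_p(\beta)+O(K\varepsilon|\beta|)\quad\text{on }C_p.\tag{2.3}$$

### The energy

For neck sizes $\tau\in(0,\infty)^P$ put $\bar\tau=\max\tau_p$, $\ell_p=\log(2\varepsilon/\tau_p)$, and
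$$E(\theta,\tau)=\sum_p\tau_p^2\Big(\log\frac2{\tau_p}+\gamma+\frac12\Big)+\frac12\sum_{p\ne q}A_{pq}G(p,q)\tau_p\tau_q .$$
Its gradient and Hessian in $\tau$ are
$$(E_\tau)_p=2\tau_p\log\frac2{\tau_p}+R_p(\tau),\qquad (E_{\tau\tau}\beta)_p=2\beta_p\Big(\log\frac2{\tau_p}-1\Big)+R_p(\beta).\tag{2.4}$$

Call $(\theta,\tau)$ *matched* if $\tau$ is positive and $\Gamma$-invariant and
$$\bar\tau<e^{-\Lambda},\qquad E_\tau=0,\qquad W_j[\tau]\ge0\ \text{ for all }j.$$
Let $\mathcal P$ be the set of matched pairs. Since $\tau\cdot E_\tau=2E-\sum\tau_p^2$, we have
$$E=\tfrac12\sum_p\tau_p^2\quad\text{on }\mathcal P.\tag{2.5}$$

## 3. The matching equations

We use Kato's inequality in the following form. If $y\in H^1\cap C^0(S)$ and $Ly=\sum h_q\sigma_q$ with bounded $h_q$, then
$$L|y|\ge\operatorname{sgn}(y)\sum h_q\sigma_q\tag{3.1}$$
when tested against any nonnegative $\psi\in H^1\cap C^0$. To prove it, test the equation with $\psi y/\sqrt{y^2+a^2}$ and let $a\to0$.

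Define $T(0)=0$ and
$$T(t)=t\max\{2\log(2\varepsilon/t),\Lambda\}.$$
This is an increasing homeomorphism of $[0,\infty)$ with $T'\ge\Lambda/2$ almost everywhere. If $0<\tau_p<e^{-\Lambda}$, then $T(\tau_p)=2\tau_p\ell_p$, and (2.3) gives
$$W_{j(p)}[\tau]=T(\tau_p)-(E_\tau)_p+O(K\varepsilon\bar\tau)\quad\text{on }C_p.\tag{3.2}$$

Call a nonzero $\tau\in[0,\infty)^P$ *almost matched* if, with $\eta=\varepsilon^{1/2}\bar\tau$,
$$W_j[\tau]\ge-\eta\ \text{ on }S,\qquad |W_{j(p)}[\tau]-T(\tau_p)|\le\eta\ \text{ on }C_p$$
for all $j$ and $p$. By (3.2), matched implies almost matched.

**Lemma 4.** *Let $\tau$ be almost matched.*

*(a) We have $\tau_p\ge\bar\tau/\kappa$ for all $p$, $W_j[\tau]\ge\bar\tau/\kappa$ for all $j$, and $\bar\tau\ge e^{-m^2}$.*

*(b) If $\bar\tau<e^{-\Lambda}$, then $|\beta|\le K|E_{\tau\tau}\beta|$ for all $\beta\in\mathbb R^P$.*

*Proof.* (a) Write $W_j=W_j[\tau]$ and $Q_j=\sum_{P_j}\tau_p$. Integrating (2.2) over $S$ gives $(AQ)_j\ge-8\eta$. Hence $Q_j+4\eta j(N-j)$ is concave on $\{0,\dots,N\}$. It vanishes at both ends and has maximum at least $\bar\tau$, so it is at least $\bar\tau/N$ for $0<j<N$. Each layer therefore contains a point $q$ with
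$$\tau_q\ge\bar\tau/(2Nn).\tag{3.3}$$

Next we compare points within one layer. Let $f=W_j+2\eta\ge\eta$. For $p\in P_j$ we have $f\ge\Lambda\tau_p$ on $C_p$. Also
$$-\Delta f\ge-4\eta-4\pi\sum_{p\in P_j}\tau_p\sigma_p.$$
Testing with $1/f$ gives
$$\int_S|\nabla\log f|^2\le16\pi+4\pi n/\Lambda .$$
Let $\zeta_p$ be the mean-zero solution of $\Delta\zeta_p=1-4\pi\sigma_p$. Both $\sup|\zeta_p|$ and $\int|\nabla\zeta_p|^2$ are at most $C|\log\varepsilon|$. Pairing $\nabla\zeta_p$ with $\nabla\log f$ shows that the average of $\log f$ on $C_p$ differs from its average on $S$ by at most
$$C(n|\log\varepsilon|/\Lambda)^{1/2}\le Cm^{0.553}.$$
Thus $T(\tau_p)+3\eta\ge\exp(-Cm^{0.553})\,T(\tau_q)$ for $p,q\in P_j$. With (3.3) this gives
$$T(\tau_p)\ge\bar\tau\exp(-m^{0.555})\quad\text{for all }p.\tag{3.4}$$

On the other hand, $T(\bar\tau)\le\max_j\sup|W_j|+\eta\le m^2\bar\tau$. This implies $\bar\tau\ge e^{-m^2}$. It also implies, for $0<s\le1$,
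$$T(s\bar\tau)\le sT(\bar\tau)+2s\bar\tau\log(1/s)\le2m^2s^{1/2}\bar\tau.$$
Combining this with (3.4) gives $\tau_p\ge\bar\tau/\kappa$.

Finally, fix $p\in P_j$. The function $W_j-4\eta\zeta_p$ is superharmonic off the circles of layer $j$. The minimum principle and (3.4) give $W_j\ge\bar\tau/\kappa$.

(b) Put $y_j=W_j[\beta]$ and $\mu=|E_{\tau\tau}\beta|+K\varepsilon|\beta|$. By (2.3) and (2.4),
$$|y_{j(p)}-2\beta_p(\ell_p-1)|\le\mu\quad\text{on }C_p .$$
So $y_{j(p)}$ has the sign of $\beta_p$ on $C_p$ unless $|\beta_p|\le\mu$. The off-diagonal entries of $A$ are nonpositive, so (3.1) gives
$$L|y_j|\ge2\pi\sum_qA_{jq}|\beta_q|\sigma_q-8\pi\mu\sum_{q\in P_j}\sigma_q .$$

Let $\psi=A^{-1}W[\tau]$. By (a), $0\le\psi_j\le K\bar\tau$. By (2.2), $L\psi_j=2\pi\sum_{P_j}\tau_p\sigma_p$. Test the last inequality with $\psi_j$ and sum over $j$:
$$\sum_p\tau_p\int|y_{j(p)}|\,d\sigma_p\ \ge\ \sum_p|\beta_p|\int W_{j(p)}[\tau]\,d\sigma_p-K\mu\bar\tau .$$
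The left side is at most $2\sum\tau_p|\beta_p|(\ell_p-1)+n\mu\bar\tau$. The sum on the right is at least $2\sum\tau_p|\beta_p|\ell_p-n\eta|\beta|$. The terms containing $\ell_p$ cancel, leaving
$$\sum_p\tau_p|\beta_p|\le K\bar\tau(\mu+\varepsilon^{1/2}|\beta|).$$
By (a), $|\beta|\le K|E_{\tau\tau}\beta|+K\varepsilon^{1/2}|\beta|$. The last term can be absorbed. ∎

**Lemma 5.** *There is a matched pair with $\bar\tau\le2e^{-2\Lambda}$.*

*Proof.* Let $Z\subset S$ be the union of the two circles $x_3=\pm1/\sqrt3$. Choose $\theta$ so that every layer uses both circles. Place the remaining colatitudes of each layer in $[\pi/4,3\pi/4]$, with spacing at least $c/k$. Then $\operatorname{sep}\theta\ge c/m$.

*Step 1: coercivity.* For $w\in H^1(S;\mathbb R^{N-1})$ put
$$\mathcal D=\int\langle A^{-1}\nabla w,\nabla w\rangle,\qquad \mathcal V=\int\langle A^{-1}w,w\rangle,\qquad \mathcal B=\sum_p\int w_{j(p)}^2\,d\sigma_p .$$
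The components of $S\setminus Z$ are the nodal domains of $3x_3^2-1$, so each has first Dirichlet eigenvalue $6$. By compactness, scalar functions therefore satisfy
$$5\int f^2\le\int|\nabla f|^2+C\int_Zf^2.$$
Applying this to the components of $A^{-1/2}w$ gives $5\mathcal V\le\mathcal D+CN^2\sum_j\int_Zw_j^2$.

The discs $B_{10/m}(p)$ with $p\in P_j\cap Z$ cover $Z$ with bounded overlap. On such a disc, the mean of $f$ differs from $\int f\,d\sigma_p$ by at most $C|\log\varepsilon|^{1/2}\|\nabla f\|_{L^2}$. The scaled trace and Poincaré inequalities then give
$$\int_Zw_j^2\le\frac Cm\sum_{p\in P_j}\int w_j^2\,d\sigma_p+\frac{C|\log\varepsilon|}m\int|\nabla w_j|^2 .$$
Since $N^2/m\le m^{-0.75}$, we obtain $5\mathcal V\le(1+o(1))\mathcal D+o(1)\mathcal B/\Lambda$. Hence
$$\mathcal D-4\mathcal V+\mathcal B/\Lambda\ge(\mathcal D+\mathcal V)/20.\tag{3.5}$$

*Step 2: a nonnegative minimizer.* Let $\Phi$ be the even function with $\Phi(0)=0$ and $\Phi'=T^{-1}$ on $[0,\infty)$. Consider
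$$I(w)=\tfrac12(\mathcal D-4\mathcal V)+2\pi\sum_p\int\Phi(w_{j(p)})\,d\sigma_p$$
on $\Gamma$-invariant $w$. The function $\Phi(t)-t^2/(2\Lambda)$ is bounded, so $I$ is coercive by (3.5). Traces are compact, so $I$ has a minimizer $w$. Since $\Phi(t)=o(t^2)$ at $0$, small nonzero constants have $I<0$. Thus $w\ne0$.

By symmetry, $w$ solves the full Euler–Lagrange system
$$Lw_j=2\pi\sum_qA_{jq}\rho_q\sigma_q,\qquad \rho_q=\Phi'(w_{j(q)})|_{C_q}.$$
As $\rho_q\in L^2(\sigma_q)$, Green's representation shows that $w$ is continuous. Testing with $A^{-1}w$ gives
$$(\mathcal D-4\mathcal V)(w)=-2\pi\sum_q\int\rho_qw_{j(q)}\,d\sigma_q.\tag{3.6}$$

Let $w^*=(|w_j|)_j$. By (3.1), $Lw^*_j\ge2\pi\sum_qA_{jq}|\rho_q|\sigma_q$. Test this with $A^{-1}w^*\ge0$ and compare with (3.6). We obtain $(\mathcal D-4\mathcal V)(w^*)\le(\mathcal D-4\mathcal V)(w)$. So $w^*$ is also a minimizer, and we may assume $w\ge0$.

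*Step 3: almost matching.* Put $\tau_p=\int\rho_p\,d\sigma_p\ge0$. Then $\tau\ne0$, because $L$ is invertible. Let $\varpi=\max_p\operatorname{osc}_{C_p}w_{j(p)}$, so that $|\rho_p-\tau_p|\le2\varpi/\Lambda$.

If $h$ has mean zero on $C_q$, then
$$\Big|\int G(x,\cdot)\,h\,d\sigma_q\Big|\le C\|h\|_\infty\min\{1,\varepsilon/d(x,q)\}.$$
The equation for $w_j$ involves at most three layers, and each has at most one point within $\delta/4$ of $x$. Hence $|w_j-W_j[\tau]|\le C\varpi/\Lambda$.

By (2.3), $\varpi\le K\varepsilon\bar\tau+C\varpi/\Lambda$, so $\varpi\le K\varepsilon\bar\tau$. Moreover, $w_{j(p)}$ takes the value $T(\tau_p)$ somewhere on $C_p$. Therefore $\tau$ is almost matched.

*Step 4: smallness.* Suppose $\bar\tau>e^{-2\Lambda}$. Lemma 4(a) and Step 3 give $\rho_p\ge\bar\tau/(2\kappa)\ge e^{-3\Lambda}$. Hence $w_{j(p)}=T(\rho_p)\le6\Lambda\rho_p$ on $C_p$. Then (3.6) gives $\mathcal D-4\mathcal V+\mathcal B/\Lambda\le0$, contradicting (3.5). So $\bar\tau\le e^{-2\Lambda}$.

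*Step 5: exact matching.* By (3.2), $|E_\tau|\le2\varepsilon^{1/2}\bar\tau$. For $|\beta|\le\varepsilon^{1/4}\bar\tau$, the Hessians at $\tau$ and $\tau+\beta$ differ by $O(\kappa\varepsilon^{1/4})$. By Lemma 4(b),
$$\beta\mapsto\beta-E_{\tau\tau}(\tau)^{-1}E_\tau(\tau+\beta)$$
is a contraction of the set of invariant $\beta$ in this ball. Its fixed point satisfies $E_\tau(\tau+\beta)=0$. Lemma 4(a) gives $\tau+\beta>0$ and $W_j[\tau+\beta]>0$. ∎

By Lemma 4 and the implicit function theorem, $\mathcal P$ is locally the graph of a smooth function $\tau(\theta)$, with
$$|\partial_\theta\tau|\le K\bar\tau.\tag{3.7}$$
Define
$$\mathcal P_0=\{(\theta,\tau)\in\mathcal P:\ \operatorname{sep}\theta\ge\delta,\ E\le e^{-3\Lambda}\}.$$
This set is compact. Indeed, separation keeps the colatitudes in $[\delta/2,\pi-\delta/2]$, while Lemma 4(a) and (2.5) keep each $\tau_p$ in a compact subset of $(0,e^{-\Lambda})$. The pair constructed in Lemma 5 lies in $\mathcal P_0$ and has $E<\frac12e^{-3\Lambda}$.

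**Lemma 6.** *If $(\theta,\tau)\in\mathcal P_0$ and $\operatorname{sep}\theta=\delta$, then some point of $\mathcal P_0$ has energy at most $(1-\delta)E(\theta,\tau)$.*

*Proof.* Let $p_0,q_0$ be interacting points at distance $\delta$, and let $x_0$ be the colatitude of $p_0$. Consider the numbers $|x-x_0|$, where $x$ is $0$, $\pi$, or a colatitude in $\theta$. There are at most $k+2$ of them. So for some $r=\delta\kappa^{3i}$ with $0\le i\le k+2$, none lies in $(r,\kappa^3r]$. Since $k\log\kappa\le m^{0.685}$, we have $r\le\delta^{1/2}$.

The *cluster* consists of the points of $P$ whose colatitude is within $r$ of $x_0$. It contains $p_0$ and $q_0$. For $0\le t\le1$ we move the cluster as follows and fix all other points.

- *Case A: neither $0$ nor $\pi$ is within $r$ of $x_0$.* Replace each colatitude $x$ in the cluster by $x_0+e^t(x-x_0)$. Call an interacting pair *near* if both points are in the cluster and on the same meridian.
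- *Case B: one of them, say $0$, is within $r$ of $x_0$.* Replace $x$ by $e^tx$. Call every interacting pair in the cluster *near*.

Points $p,q\in P$ on different meridians satisfy $d(p,q)\ge c\,d(p,\text{poles})/m$. Hence an interacting pair that is not near is either outside the cluster, and so fixed, or stays at distance at least $c\kappa^3r/m$. In particular $(p_0,q_0)$ is near.

For near pairs, $\frac d{dt}\log d(p,q)=1+O(r^2)$. So the separation stays at least $\delta$, and $\frac d{dt}G(p,q)=-1+O(r)$ for near pairs. All speeds are $O(r)$, so $\frac d{dt}G(p,q)=O(m\kappa^{-3})$ for the other pairs.

Lift the path locally to $\mathcal P$. Since $E_\tau=0$,
$$\frac{dE}{dt}=-\frac12\sum_{\rm near}A_{pq}\tau_p\tau_q+O(n^2m\kappa^{-3}\bar\tau^2).$$
We claim that the sum is at least $2\bar\tau^2/\kappa^2$.

In Case A, near points belong to the same layer, because adjacent layers use different meridians. The same is true in Case B if $N=2$. All terms are then positive, and the pair $(p_0,q_0)$ proves the claim by Lemma 4(a).

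In Case B with $N\ge3$, the cluster is a union of orbits with $m$ points each. Let $Q_j$ be the sum of $\tau_p$ over its points in layer $j$. Each of these $\tau_p$ is at most $Q_j/m$. Hence
$$\sum_{\rm near}A_{pq}\tau_p\tau_q=\langle AQ,Q\rangle-2\sum_{\rm cluster}\tau_p^2\ge\Big(\frac4{N^2}-\frac2m\Big)\sum_jQ_j^2\ge\frac{2m^2\bar\tau^2}{N^2\kappa^2}.$$
This proves the claim.

It follows that $dE/dt\le-\bar\tau^2/(2\kappa^2)\le-E/(n\kappa^2)$. The lift stays in the compact set $\mathcal P_0$, so it exists up to $t=1$. Finally, $\exp(-1/(n\kappa^2))\le1-\delta$. ∎

## 4. Gluing

Fix $(\theta,\tau)\in\mathcal P$ and write $u_i=u_i[\tau]$. Recall that $\bar\tau$ is smaller than any fixed power of $\varepsilon$.

### The approximate surface

About $p\in P_j$ use geodesic polar coordinates $(r,\varphi)$. Measure $\varphi$ from the direction of increasing colatitude, or from a mirror if $p$ is the pole. Invariant functions are then even in $\varphi$.

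The function $(u_j+u_{j+1})/2$ is smooth near $p$. Let $z_p=O(K\bar\tau)$ be its value at $p$. By (2.1) and $E_\tau=0$, for $r\le\delta/4$ we have
$$u_{j+1}=z_p+\tau_p\log\frac{2r}{\tau_p}+O(K\bar\tau r),\qquad u_j=z_p-\tau_p\log\frac{2r}{\tau_p}+O(K\bar\tau r).\tag{4.1}$$
These estimates persist under any fixed number of the derivatives $r\partial_r$ and $\partial_\varphi$.

Define $U_i\in C^0(S)$ as follows. On $B_\varepsilon(p)$, for $p\in P_{i-1}\cup P_i$, set
$$U_i=z_p\pm\tau_p\operatorname{arccosh}\max(r/\tau_p,1),$$
with the plus sign for $p\in P_{i-1}$. Outside the corresponding discs $B_{2\varepsilon}(p)$, set $U_i=u_i$. In between, interpolate with a fixed cutoff function of $r/\varepsilon$. By (4.1),
$$U_i-u_i=O(K\varepsilon\bar\tau)\quad\text{on }\varepsilon/2\le r\le2\varepsilon,\tag{4.2}$$
again with scaled derivatives.

*Sheet $i$* is the graph of $U_i$ over the complement of the discs $B_{\tau_p}(p)$, $p\in P_{i-1}\cup P_i$. The sheets join smoothly through the *necks*
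$$r=\tau_p\cosh s,\qquad z=z_p+\tau_ps,\qquad |s|\le s_p:=\operatorname{arccosh}(\varepsilon/\tau_p).$$
By Lemma 4(a), $s_p\le Cm^2$. Also $e^{-s_p}\le\varepsilon$.

The result is a closed, connected, $\Gamma$-invariant surface $M$ of Euler characteristic $2N-2n$. Choose the unit normal $\nu$ that points up on even sheets and down on odd sheets.

On sheet $i$, let $\varrho=(r\sin r)^{1/2}$ within distance $\delta/8$ of $P_{i-1}\cup P_i$, and let $\varrho=\delta$ beyond distance $\delta/4$. Interpolate by a cutoff. Put $\hat g=\varrho^{-2}g_M$, with area element $d\hat A$. On the necks, $d\hat A=ds\,d\varphi$.

After dilation by $1/\varrho(x)$, a fixed-size neighbourhood of any $x\in M$ is smoothly close to a piece of a plane or of a Euclidean catenoid, with uniformly bounded curvature. So $(M,\hat g)$ has uniformly bounded geometry. Its area is at most $K$. Let $\|\cdot\|_l$ denote the $C^{l,1/2}$ norm of $\hat g$.

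### The equation

For small $v$, let $M_v$ be the normal graph $x\mapsto\exp_x(v\nu)$. Define $\mathcal H(v)$ by
$$\frac d{dt}\Big|_{0}\mathcal A(M_{v+tf})=-\int_M\mathcal H(v)f\,d\hat A .$$
Then $M_v$ is a self-shrinker exactly when $\mathcal H(v)=0$. Write $\mathcal H(v)=\mathcal H(0)+Jv+\mathcal Q(v)$, where $J$ is the linearization at $0$. We need three estimates.

*The quadratic term.* In the dilated neighbourhood of $x$, $\mathcal H(v)/\varrho(x)$ is a quasilinear expression in $v/\varrho(x)$ with uniformly smooth coefficients. Since $\varrho\ge\bar\tau/(2\kappa)$,
$$\|\mathcal Q(v)-\mathcal Q(v')\|_0\le K\bar\tau^{-1}(\|v\|_2+\|v'\|_2)\|v-v'\|_2\quad\text{if }\|v\|_2,\|v'\|_2\le\varepsilon^{1/2}\bar\tau.\tag{4.3}$$

*The linear term.* On a neck, the dilated metric, weight and surface are within $O(\varepsilon)$ of those of an unweighted Euclidean catenoid. On sheet $i$, at distance at least $\varepsilon^2$ from $P_{i-1}\cup P_i$, the dilated surface is within $O(K\bar\tau/\varepsilon^2)$ of the slice $z=0$. On these two regions, respectively,
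$$J=J_0+O(\varepsilon),\qquad J=\varrho^2L+O(\varepsilon),\qquad\text{where }J_0=\partial_s^2+\partial_\varphi^2+2\operatorname{sech}^2s.\tag{4.4}$$
The errors are second-order operators whose coefficients are $O(\varepsilon)$ in $\|\cdot\|_0$.

*The initial error.* We have
$$\|\mathcal H(0)\|_0\le K\varepsilon\bar\tau.\tag{4.5}$$
Indeed, $\mathcal H(0)=-\varrho^2(\omega H_M+\omega'\langle\nu,\partial_z\rangle)$, where $H_M$ is the mean curvature in the product metric. On a neck,
$$H_M=\pm\Big(\cot r-\frac1r\Big)\frac{\tau_p}r=O(\bar\tau),\qquad \omega'=O(K\bar\tau),\qquad \varrho\le\varepsilon.$$
Where $r\ge\varepsilon/2$, we have $\mathcal H(0)=\pm\varrho^2LU_i+O(K\bar\tau^2/\varepsilon)$. There (4.2) and $Lu_i=0$ apply. The same bounds hold for scaled derivatives.

### The linear estimate

Fix a smooth function $\chi\ge0$ supported in $[-1,1]$, not identically zero. Put $Z_p=\chi(s)\cos\varphi$ on the neck at $p$, and $Z_p=0$ elsewhere. Let $\mathcal X$ be the space of invariant $v\in C^{2,1/2}(M)$ with $\int vZ_p\,d\hat A=0$ for all $p$. At a polar neck this condition follows from invariance.

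Below, $a=(a_p)$ ranges over the $k$-dimensional space of invariant vectors that vanish at the polar neck, if there is one.

**Lemma 7.** *The map $(v,a)\mapsto f=Jv-\sum a_pZ_p$, with $v\in\mathcal X$, is an isomorphism onto the invariant functions in $C^{0,1/2}(M)$. Moreover $\|v\|_2+|a|\le K\|f\|_0$.*

*Proof.* The map has Fredholm index zero, so it suffices to prove the estimate. Put $\mu=\|f\|_0+\varepsilon\|v\|_2$.

*Step 1: the necks.* On the neck at $p\in P_j$ we have $J_0v=a_pZ_p+O(\mu)$. Pair this with the Jacobi field $\operatorname{sech}s\cos\varphi$. The boundary terms are $O(e^{-s_p}\|v\|_2)$, so $|a_p|\le C\mu$.

The mean $v_0(s)$ of $v$ over circles satisfies $v_0''+2\operatorname{sech}^2s\,v_0=O(\mu)$. The homogeneous solutions $\tanh s$ and $s\tanh s-1$ have Wronskian $1$. Since $s_p\le K$, variation of constants from $s=0$ shows that $v_0$ is a combination of them, with coefficients $O(\|v\|_2)$, up to an error $O(K\mu)$.

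For the other modes we use the following inequality. If $y\in H^1(\mathbb R\times S^1)$ is even in $\varphi$ and has mean zero on circles, then
$$\|y\|_{H^1}^2\le C\int(|\nabla y|^2-2\operatorname{sech}^2s\,y^2)+C\Big(\int y\chi\cos\varphi\Big)^2.\tag{4.6}$$
For the modes $\cos l\varphi$ with $l\ge2$, this follows from $l^2-2\ge l^2/2$. For $l=1$, the operator $-\partial_s^2+1-2\operatorname{sech}^2s$ has the positive ground state $\operatorname{sech}s$, with isolated eigenvalue $0$, and $\int\chi\operatorname{sech}s>0$. This proves (4.6).

Let $b$ be the harmonic function on $[-s_p,s_p]\times S^1$ with the boundary values of $v-v_0$. It has no zero mode, so $|b|\le C\|v\|_2e^{|s|-s_p}$. The function $y=v-v_0-b$ vanishes on the boundary and satisfies
$$|J_0y|\le C\mu,\qquad \Big|\int y\chi\cos\varphi\Big|\le C\mu.$$
By (4.6), $\|y\|_{H^1}\le K\mu$. Also $|b|\le C\mu$ where $r\le4\varepsilon^2$. Interior estimates now give
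$$(-1)^{j+1}v=\alpha_p\tanh s+\beta_p(s\tanh s-1)+O(K\mu)\quad\text{in }C^2(\hat g)\text{ on }r\le3\varepsilon^2,\tag{4.7}$$
where $|\alpha_p|+|\beta_p|\le C\|v\|_2$.

*Step 2: the sheets.* Let $v_i=(-1)^iv$ on sheet $i$, regarded as a function on a subset of $S$. On the annulus $\varepsilon^2\le r\le3\varepsilon^2$ about $p\in P_j$, (4.7) reads
$$v_{j+1}=\alpha_p+\beta_p\Big(\log\frac{2r}{\tau_p}-1\Big)+O(K\mu),\qquad v_j=\alpha_p-\beta_p\Big(\log\frac{2r}{\tau_p}-1\Big)+O(K\mu).\tag{4.8}$$
So on each such annulus, $v_i-u_i[\beta]$ is within $O(K\mu)$, in $C^2(\hat g)$, of a constant of size at most $K\|v\|_2$.

Cut this function off to that constant across $\varepsilon^2\le r\le2\varepsilon^2$, and extend it by the constant inside. By (4.4), the resulting $y_i\in C^2(S)$ satisfies
$$|Ly_i|\le K\mu\sum_{p\in P_{i-1}\cup P_i}\max(d(\cdot,p),\varepsilon^2)^{-2}.$$
The integral of each summand against $|G(x,\cdot)|$ is at most $C|\log\varepsilon|^2$. Hence $|y_i|\le K\mu$. That is,
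$$v_i=u_i[\beta]+O(K\mu)\quad\text{at distance at least }2\varepsilon^2\text{ from }P_{i-1}\cup P_i.\tag{4.9}$$

*Step 3: matching.* Compute $v_{j+1}-v_j$ at $r=2\varepsilon^2$ in two ways: from (4.8), and from (4.9) and (2.1). This gives
$$2\beta_p\Big(\log\frac2{\tau_p}-1\Big)+R_p(\beta)=O(K\mu).$$
The left side is $(E_{\tau\tau}\beta)_p$, so Lemma 4(b) gives $|\beta|\le K\mu$. Then (4.9), (4.8) and (4.7) give $|\alpha|\le K\mu$ and $\sup|v|\le K\mu$.

Schauder estimates yield $\|v\|_2+|a|\le K\|f\|_0+K\varepsilon\|v\|_2$. The last term can be absorbed. ∎

### The reduced problem

By (4.3), (4.5) and Lemma 7, the contraction mapping theorem gives a unique solution of
$$\mathcal H(v)=\sum_pa_pZ_p,\qquad v\in\mathcal X,\qquad \|v\|_2\le\varepsilon^{1/2}\bar\tau.$$
It satisfies
$$\|v\|_2+|a|\le K\varepsilon\bar\tau.\tag{4.10}$$

Identify the surfaces $M$ for nearby points of $\mathcal P$ by a smooth family of equivariant diffeomorphisms that preserve $(s,\varphi)$ on $|s|\le2$. Then $\mathcal X$ and $Z_p$ do not depend on the parameters. By the implicit function theorem and uniqueness, $(v,a)$ depends smoothly on them. Thus
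$$\mathcal R(\theta,\tau)=\mathcal A(M_v)$$
is a smooth function on $\mathcal P$.

**Lemma 8.** *At a critical point of $\mathcal R$ we have $a=0$.*

*Proof.* Move one nonpolar orbit $\mathcal O\subset P$ along its meridians at unit speed. The velocity of $M_v$ is $V+\dot v\,\xi$. Here $V$ is the velocity with $v$ held fixed, and $\xi$ is the unit tangent of the normal geodesic. If $\nu_v$ is the normal of $M_v$, the first variation formula gives
$$0=\dot{\mathcal R}=-\sum_pa_p\int Z_p\Big(\dot v+\frac{\langle V,\nu_v\rangle}{\langle\xi,\nu_v\rangle}\Big)ds\,d\varphi .$$
The terms containing $\dot v$ vanish, because $\dot v\in\mathcal X$.

On $|s|\le1$, the surface $M_v$ is given in the polar coordinates about $p$ by
$$r=\tau_p\cosh s\mp v\operatorname{sech}s,\qquad z=z_p+\tau_ps\pm v\tanh s,$$
with signs depending only on the layer. By (3.7), $\dot\tau_p$ and $\dot z_p$ are $O(K\bar\tau)$. If $p\notin\mathcal O$, the coordinate system is fixed. If $p\in\mathcal O$, it moves by a rotation of $S$ that carries $p$ at unit speed in the direction $\varphi=0$.

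By (4.10), $\nu_v$ and $\xi$ equal $\nu+O(K\varepsilon)$. The quotient in the integral is therefore $\mp\operatorname{sech}s\cos\varphi+O(K\varepsilon)$ for $p\in\mathcal O$, and $O(K\varepsilon)$ otherwise. It follows that $|a_p|\le K\varepsilon|a|$ for $p\in\mathcal O$. Since $\mathcal O$ was arbitrary, $a=0$. ∎

**Lemma 9.** *On $\mathcal P$ we have $\mathcal R=4\pi N-2\pi E\,(1+O(K\varepsilon))$.*

*Proof.* By (4.3), (4.5) and (4.10),
$$\mathcal A(M_v)-\mathcal A(M)=-\int_0^1\!\!\int\mathcal H(tv)\,v\,d\hat A\,dt=O(K\varepsilon^2\bar\tau^2).$$
We compute $\mathcal A(M)$ modulo $O(K\varepsilon\bar\tau^2)$.

Let $\Omega_i$ be $S$ with the discs $B_\varepsilon(p)$, $p\in P_{i-1}\cup P_i$, removed. On $\Omega_i$ we have $|U_i|+\varepsilon|\nabla U_i|\le K\bar\tau$. By Taylor expansion, (4.2) and $Lu_i=0$, the part of sheet $i$ over $\Omega_i$ contributes
$$|\Omega_i|+\frac12\int_{\Omega_i}(|\nabla u_i|^2-4u_i^2)=|\Omega_i|-\frac12\sum_{p\in P_{i-1}\cup P_i}\oint_{C_p}u_i\,\partial_ru_i .$$
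By (4.1), the two boundary terms at $p$ add up to
$$-\pi\big[(z_p+\tau_p\ell_p)\tau_p-(z_p-\tau_p\ell_p)\tau_p\big]=-2\pi\tau_p^2\ell_p .$$

On the neck, $\omega=1+O(K\bar\tau^2)$ and the area is $O(\varepsilon^2)$, so the weight can be ignored. The area of the neck minus $2|B_\varepsilon|$ is
$$4\pi\int_{\tau_p}^\varepsilon\Big(\frac r{\sqrt{r^2-\tau_p^2}}-1\Big)\sin r\,dr-4\pi\int_0^{\tau_p}\sin r\,dr=2\pi\tau_p^2\ell_p-\pi\tau_p^2+O(K\varepsilon^2\bar\tau^2).$$

Summing, the logarithmic terms cancel, and $\mathcal R=4\pi N-\pi\sum\tau_p^2+O(K\varepsilon\bar\tau^2)$. Now use (2.5). ∎

**Lemma 10.** *The surface $M_v$ is embedded.*

*Proof.* Put $b_p=\tau_p(\operatorname{arccosh}\max(r/\tau_p,1)-s_p)\le0$ on $B_\varepsilon(p)$, and $b_p=0$ elsewhere. By (4.1), (4.2) and the formula following (2.2),
$$U_{j+1}-U_j=W_j[\tau]+2\sum_{P_j}b_p-\sum_{P_{j-1}\cup P_{j+1}}b_p+O(K\varepsilon\bar\tau).$$
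By Lemma 4(a), this is at least $\bar\tau/(2\kappa)$ outside the discs $B_\varepsilon(p)$, $p\in P_j$. Inside those discs it equals $2\tau_p\operatorname{arccosh}\max(r/\tau_p,1)$ exactly. Thus $U_1\le\dots\le U_N$, and
$$U_{j+1}-U_j\ge\bar\tau/(2\kappa)\quad\text{outside }\bigcup_{p\in P_j}B_{2\tau_p}(p).\tag{4.11}$$
The exceptional discs of adjacent layers are disjoint. The definition of $U_i$ also gives $|U_i(y)-U_i(y')|\le K(\bar\tau\,d(y,y'))^{1/2}$.

Suppose $x,x'\in M$ have the same image in $M_v$. By (4.10), their ambient distance is at most $K\varepsilon\bar\tau$. If they lie on sheets $i<i'$, then $U_{i'}-U_i\le K\varepsilon^{1/2}\bar\tau$ at the projection of $x$ to $S$. By (4.11), $i'=i+1$ and both points lie in the part $r\le3\tau_p$ of one neck.

In this case, and also when they lie on the same sheet, their $\hat g$-distance is $o(1)$. After dilation by $1/\varrho(x)$, the normal graph map on a fixed-size neighbourhood of $x$ is a $C^1$-small perturbation of a uniformly bi-Lipschitz embedding. Hence $x=x'$. ∎

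## 5. Proofs of the main results

### Proof of Theorem 2

Let $(\theta,\tau)$ maximize $\mathcal R$ on the nonempty compact set $\mathcal P_0$. By Lemma 9,
$$E(\theta,\tau)\le(1+K\varepsilon)\min_{\mathcal P_0}E .$$
The minimum is less than $\frac12e^{-3\Lambda}$, so $E(\theta,\tau)<e^{-3\Lambda}$. Since $(1+K\varepsilon)(1-\delta)<1$, Lemma 6 gives $\operatorname{sep}\theta>\delta$.

Thus $(\theta,\tau)$ is an interior point of $\mathcal P_0$ in $\mathcal P$, and so a critical point of $\mathcal R$. By Lemmas 8 and 10 and elliptic regularity, $M_v$ corresponds to a smooth, closed, connected, embedded, $\Gamma$-invariant self-shrinker $\Sigma\subset\mathbb R^3$. We check the four properties.

1. The Euler characteristic is $2N-2n$, so the genus is $n-N+1$.

2. We have $|z|\le K\bar\tau\le Ke^{-\Lambda}$ on $M_v$. Lemma 9 gives
$$\lambda(\Sigma)=\frac{\mathcal R}{\pi e}=\frac{4N}e-\frac{2E}e(1+o(1)),\qquad 0<E<e^{-3\Lambda}.$$

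3. On a self-shrinker, $H=0$ exactly where the position vector is tangent. This is where $\langle\nu_v,\partial_z\rangle=0$. On $M$, the function $\langle\nu,\partial_z\rangle$ equals $\pm\tanh s$ on the necks and $\pm1+o(1)$ elsewhere. Passing to $M_v$ changes it by $O(K\varepsilon)$ in $C^1(\hat g)$. So its zero set consists of one circle close to $\{s=0\}$ in each neck.

4. The necks have total area $O(n\varepsilon^2)\to0$. The rest of $M_v$ consists of $N$ graphs whose $C^1$ norms tend to zero, over domains whose complements in $S$ have area tending to zero. ∎

### Proof of Theorem 1

For (b), apply Theorem 2 with $N=2$ and $k_1=2$, choosing $m$ and $\iota$ so that $g=2m+\iota-1$.

For (a), we must write $g=mk-N+1$ with $N$ large. We use van der Corput's estimate [Ti, Theorem 5.13] for the ninth derivative. It states that if $f$ is real and smooth on $[x,2x]$, with $x\geq1$ and $0<\mu\le|f^{(9)}|\le C\mu$, then
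$$\sum_{x<k\le2x}e^{2\pi if(k)}=O\big(x\mu^{1/510}+x^{1-1/128}\mu^{-1/510}\big).$$

Take $x=\frac12g^{1/9}$ and $f(t)=-hg/t$, where $h\ne0$ is a fixed integer. Then $\mu$ is comparable to $1/x$, so the sum is $o(x)$. By Weyl's criterion, the fractional parts $\{-g/k\}$, $x<k\le2x$, become equidistributed as $g\to\infty$.

So for every large $g$ there is an integer $k\in(x,2x]$ with $\frac14<\{-g/k\}<\frac13$. Define the integers
$$D=k\{-g/k\},\qquad N=D+1,\qquad m=(g+D)/k .$$
They satisfy
$$mk-N+1=g,\qquad m\ge g^{8/9}\ge k^8,\qquad \tfrac18g^{1/9}<D<\tfrac13k .$$

Choose $k_1,\dots,k_{D-1}\in\{2,3\}$ freely, and put $k_D=k-\sum_{j<D}k_j\ge3$. For each of these $2^{D-1}$ sequences, Theorem 2 with $\iota=0$ gives a $\Gamma_m$-invariant self-shrinker of genus $g$ and entropy at least $4N/e-1$.

A congruence preserves the set $\{H=0\}$. By property 3, congruent surfaces therefore have the same sequence $(k_j)$ up to reversal. This leaves at least $2^{D-2}\ge\exp(cg^{1/9})$ congruence classes. ∎

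### Proof of Corollary 3

Fix $N$ and a prime $k\ge2N-2$. Theorem 2 realizes, with $N$ sheets, every sufficiently large $g$ such that $k$ divides $g+N-1$. So for every $B$, the genera not realized with $N$ sheets have upper density at most
$$\prod_{\substack{2N-2\le k\le B\\ k\text{ prime}}}\Big(1-\frac1k\Big).$$
This tends to $0$ as $B\to\infty$. Since $g\le2m^{9/8}$, we have $m\to\infty$ as $g\to\infty$. Properties 2 and 4 complete the proof. ∎
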